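\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{corol}{Corollary}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\F{\mathcal{F}}
\def\I{\mathbf{1}}
\def\ii{\mathrm{i}}
\def\eps{\varepsilon}

\begin{document}

\title[Densities for fractional local times]{Densities for local times and self-intersection local times of fractional Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the local time of a $d$-dimensional fractional Brownian motion with Hurst parameter $H$, at a point or along an $H$-H\"older curve, has a real analytic density on $(0,\infty)$ whenever $Hd<1$. At the starting point this density is strictly positive. We also prove that the renormalized self-intersection local time has a smooth density of Gevrey class whenever $Hd<3/2$. Both results cover the whole range in which these functionals exist. The proofs combine a resampling of the path on many short intervals with exponential estimates for the number of intervals on which the resampling is effective.
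\end{abstract}
\maketitle

\section{Introduction}

Let $B$ be a $d$-dimensional fractional Brownian motion (fBm) with Hurst parameter $H\in(0,1)$. This article is concerned with the distributions of the random variables formally given by
\begin{equation}\label{eq:objects}
L^x_T=\int_0^T\delta_0(B_t-x)\,dt,\qquad
\gamma_T=\int_0^T\!\!\int_0^t\big(\delta_0(B_t-B_s)-\E[\delta_0(B_t-B_s)]\big)\,ds\,dt .
\end{equation}
The local time $L^x_T$ exists when $Hd<1$, see Berman \cite{Berman} and Pitt \cite{Pitt}. The renormalized self-intersection local time $\gamma_T$ was introduced by Varadhan \cite{Varadhan} for planar Brownian motion. By Rosen \cite{Rosen} and Hu and Nualart \cite{HN}, it exists in $\mathbb{L}^2$ exactly when $Hd<3/2$. Our goal is to show that both variables have smooth densities throughout these ranges.

The two laws are basic limit laws. The local time is the limit of additive functionals of processes with long memory, see Jeganathan \cite{Jeg}, and it is the random variance in the associated central limit theorems, see Hu, Nualart and Xu \cite{HNX}. The variable $\gamma_T$ is the energy in the Edwards polymer model, and Le Gall \cite{LeGall} showed that it governs the fluctuations of the range of planar random walk.

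For linear Brownian motion, $L_1^0$ is distributed as $|B_1|$. For $H\ne1/2$ no such formula is available, and what is known about the law concerns its moments and its tails. Chen, Li, Rosi\'nski and Shao \cite{CLRS} obtained the logarithmic asymptotics of the upper tail. M\"onch \cite{Monch} obtained the exact order of the lower tail for $d=1$, settling a conjecture of Molchan \cite{Molchan}. For $\gamma_T$, we refer to Bass and Chen \cite{BC} for the Brownian tails, to Hu, Nualart and Song \cite{HNS} for exponential integrability, and to Hoef \cite{Hoef} for an expansion of the Brownian characteristic function. To our knowledge, even the absolute continuity of these laws has not been established for $H\neq 1/2$, nor for Varadhan's original functional.

The usual way to obtain a smooth density is to integrate by parts on Wiener space, but the functionals \eqref{eq:objects} are too rough for this. The Sobolev regularity proved for $L_T^x$ by Eddahbi et al.\ \cite{ELSVT} is of order less than $\frac1{2H}-\frac d2$. This order is always finite, and it is below one as soon as $H\ge1/(d+2)$. The variable $\gamma_T$ has one Malliavin derivative for small $H$, see Hu \cite{Hu}, but it has none for planar Brownian motion, see Albeverio, Hu and Zhou \cite{AHZ}.

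We do not differentiate the functionals. Instead, we extract from $B$ one independent Gaussian variable on each of many short intervals. Given the rest of the path, the local time is then a sum of independent terms, and its characteristic function is a product. Bounding a characteristic function by conditional independence is a classical idea; a close precedent is the treatment of the Ising magnetization by Camia, Garban and Newman \cite{CGN}. For $\gamma_T$ we add the symmetrization inequality of G\"otze \cite{Gotze}.

The main difficulty is to count the intervals that contribute to the product. The path visits the level on a sparse random set, and a visit contributes almost nothing if the memory of the process drives it through the level at high speed. We show that the local time is dominated by the number of effective intervals at the level of exponential moments, uniformly in the time horizon. It follows that $z\mapsto\E[e^{zL_T^x}]$ is bounded in a sector of opening larger than $\pi$, which yields analyticity of the density.

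The paper is organized as follows. Section \ref{sec:prel} contains the definitions, the decomposition of the path and a comparison principle. Section \ref{sec:ingr} presents the counting and contraction lemmas. They are combined in Section \ref{sec:lt}, whose main result is Theorem \ref{th:lt}. Positivity of the density is Corollary \ref{cor:pos}. The self-intersection local time is treated in Section \ref{sec:silt}, whose main result is Theorem \ref{th:silt}. The more technical proofs are collected in the appendix, Section \ref{sec:app}.

\subsection*{Notations}
We write $g_t$ for the centered Gaussian density on $\R^d$ with covariance $t\,\mathrm{Id}$, and $\ii$ for the imaginary unit. We set $y_+^\kappa=y^\kappa\I_{\{y>0\}}$. The letters $r$ and $R$ range over the dyadic integers $1,2,4,\dots$. Positive constants $c,C$ may change from line to line. They depend on $H$, $d$, the constant $\Lambda$ below and parameters fixed earlier in the argument, but never on the time horizon or otherwise on the curve $h$. Processes are taken in jointly measurable versions, and statements that hold almost surely for each $t$ are integrated in $t$ by Fubini's theorem.

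\section{Preliminaries}\label{sec:prel}

\subsection{Assumptions and basic definitions}
Let $W$ be a two-sided $d$-dimensional Brownian motion, and let $\F_t$ be generated by its increments before time $t\in\R$. We use the representation of Mandelbrot and Van Ness \cite{MVN},
\begin{equation}\label{eq:mvn}
B_t=c_H\int_\R\big((t-v)_+^\kappa-(-v)_+^\kappa\big)\,dW_v,\qquad \kappa=H-\tfrac12,
\end{equation}
normalized so that each component of $B_t-B_s$ has variance $|t-s|^{2H}$. For $t\ge0$ and $s<t$, the innovation $B_t-\E[B_t|\F_s]$ is a centered Gaussian vector independent of $\F_s$. Its components have variance at most $(t-s)^{2H}$. If $s\ge0$, the variance equals $\sigma^2(t-s)^{2H}$, where $\sigma^2=c_H^2/(2H)$.

We will use the following form of Borell's inequality. If $\Xi$ is the supremum of the norm of a continuous centered Gaussian process and $\E[\Xi]\le\mu$, then
\begin{equation}\label{eq:borell}
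\P(\Xi>y\mu)\le2e^{-cy^2},\qquad y\ge0 .
\end{equation}
All statements on the local time are made under the following assumption.

\subsection*{Assumption (H)}
\begin{itemize}
\item[(i)] $Hd<1$.
\item[(ii)] The function $h:\R\to\R^d$ satisfies $|h(t)-h(s)|\le\Lambda|t-s|^H$ for all $s,t$.
\end{itemize}

We put $b_t=B_t-h(t)$ and $L^\eps(I)=\int_Ig_\eps(b_t)\,dt$ for bounded intervals $I\subset[0,\infty)$. The next lemma is a variant of Kac's moment formula and is proved in Section \ref{app:prel}.

\begin{lem}\label{lem:mom}
As $\eps\to0$, $L^\eps(I)$ converges in $\mathbb{L}^2$ to a limit $L(I)$. If $I$ has length one and $0\le s\le\inf I$, then for every $u\ge0$,
\begin{align}
\E[L(I)|\F_s]&=\int_Ig_{\sigma^2(t-s)^{2H}}\big(\E[b_t|\F_s]\big)\,dt\le C,\label{eq:m1}\\
\E\big[L(I)e^{uL(I)}\big|\F_s\big]&\le C_u\,\E[L(I)|\F_s].\label{eq:m2}
\end{align}
\end{lem}

In particular, $L([0,T])$ has finite exponential moments of all orders. For $h\equiv x$ it is the local time $L_T^x$.

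\subsection{A decomposition into independent bumps}
The following lemma, also proved in Section \ref{app:prel}, takes the place of the Markov property.

\begin{lem}\label{lem:dec}
Let $H\in(0,1)$. Let $\varphi$ be a continuous real function supported in $[0,1]$ such that $|\widehat\varphi(\omega)|\le C(1+|\omega|)^{-1-\alpha}$ for some $\alpha>H$. There is $c_0\in(0,1]$ such that, for every finite set $\mathcal I\subset\{0,1,2,\dots\}$, the process $(B_t)_{t\ge0}$ has the same law as
\begin{equation}\label{eq:dec}
Y_t+c_0\sum_{k\in\mathcal I}\xi_k\,\varphi(t-k),\qquad t\ge0 .
\end{equation}
Here the $\xi_k$ are independent standard Gaussian vectors in $\R^d$, and $Y$ is a continuous process independent of them.
\end{lem}

\subsection{A comparison principle}
For $s>0$, let $\mathcal C(s)$ be the set of random variables $Z$ such that $\E[e^{Z/s}]\le1$. By Jensen's inequality, $\mathcal C(s)$ increases with $s$. By H\"older's inequality and Fatou's lemma,
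\begin{equation}\label{eq:sum}
Z_j\in\mathcal C(s_j)\text{ for all }j\quad\Longrightarrow\quad \sum_jZ_j\in\mathcal C\Big(\sum_js_j\Big),
\end{equation}
provided that $\sum_js_j<\infty$ and the series has an almost sure limit.

\begin{definition}
Let $U,U'$ be finite random variables depending on an integer horizon $n\ge1$ and on $h$. We write $U\preceq U'$ if $U-U'-C\in\mathcal C(C)$ for a constant $C$ that is uniform in $n$ and $h$.
\end{definition}

By \eqref{eq:sum}, such relations can be added, composed and multiplied by positive constants. Also, $U\preceq U'+\frac12U$ implies $U\preceq2U'$. The next lemma is our only source of such relations. It uses conditioning with a time lag, a device familiar from stochastic sewing, see e.g.\ Matsuda and Perkowski \cite{MP}.

\begin{lem}\label{lem:comp}
Let $s>0$, let $R$ be dyadic, and put $J_k=[kR,(k+1)R)\cap[0,n]$ for $k\ge0$.

(i) Let $X_k,X_k'\ge0$ be finitely many $\F_{(k+3)R}$-measurable variables such that $X'_k\le s$ and
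\[
2\,\E\big[X_ke^{X_k/s}\big|\F_{(k-1)R}\big]\le\E\big[X'_k\big|\F_{(k-1)R}\big].
\]
Then $\sum_k(X_k-X_k')\in\mathcal C(4s)$.

(ii) Let $x_t,x'_t\ge0$ be $\F_{t+2}$-measurable for $t\in[0,n]$. Assume that $\int_{J_k}x_t\,dt\le M$ and $\int_{J_k}x'_t\,dt\le s$ for all $k$, and that
\[
2e^{M/s}\,\E[x_t|\F_{t-R}]\le\E[x'_t|\F_{t-R}].
\]
Then $\int_0^n(x_t-x'_t)\,dt\in\mathcal C(4s)$.
\end{lem}

\begin{proof}
For $x\ge0$ and $0\le y\le1$ one has $e^{x-y}\le e^{-y}+e^x-1\le1-y/2+xe^x$. Hence $\E[e^{(X_k-X'_k)/s}|\F_{(k-1)R}]\le1$. By successive conditioning, the sum over each residue class of $k$ modulo $4$ belongs to $\mathcal C(s)$. Now (i) follows from \eqref{eq:sum}. For (ii), apply (i) to the integrals over $J_k$, noting that $t-R\ge(k-1)R$ on $J_k$.
\end{proof}

\section{Ingredients for the law of the local time}\label{sec:ingr}

In this section Assumption \textbf{(H)} is in force, $n\ge1$ is an integer, and $L=L([0,n])$.

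\subsection{Some heuristics}
By scaling, studying $L([0,T])$ at a high frequency amounts to studying $L$ at a frequency $\theta$ of order one, with $n$ large. Under \eqref{eq:dec}, the variables $L([k,k+1])$ are independent given $Y$. Call an interval good if the path stays near the curve on it and collects a local time of order one. Each good interval should reduce $|\E[e^{\ii\theta L}|Y]|$ by a fixed factor. If $N$ is the number of good intervals, this suggests
\[
\big|\E[e^{(u+\ii\theta)L}]\big|\le\E[e^{2uL-cN}],\qquad u\ge0 .
\]
The right-hand side is bounded for small $u$ provided that $L\preceq CN$.

To prove this last relation, we pass through three intermediate quantities: a weighted occupation time, the time spent near the curve, and the time at which the predicted path stays near the curve. The delicate step is the passage from the second to the third. A fast crossing cannot be followed by a quick return, unless the path has an atypically large second difference at some scale. Such second differences are costly enough to pay for all the fast crossings that they produce.

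\subsection{The counting lemmas}
Fix $A=d+2/H$ and $w(y)=(1+|y|)^{-A}$. Then
\begin{equation}\label{eq:peetre}
w(y)(1+|z|)^{-A}\le w(y+z)\le w(y)(1+|z|)^A .
\end{equation}
A time $t\in[0,n]$ is a \emph{visit} if $|b_t|\le1$. It is \emph{$K$-calm} if $\sup_{0\le u\le2}|\E[b_{t+u}|\F_t]|\le K$. We define
\[
V=\int_0^nw(b_t)\,dt,\qquad S=\int_0^n\I_{\{t\text{ is a visit}\}}\,dt,\qquad Q_K=\int_0^n\I_{\{t\text{ is }K\text{-calm}\}}\,dt .
\]
Given $0<a<a'$, we also put
\begin{equation}\label{eq:good}
G_k=\Big\{\sup_{[k,k+1]}|b|\le a',\ \ a\le L([k,k+1])\le a'\Big\},\qquad N=\sum_{k=0}^{n-1}\I_{G_k}.
\end{equation}
The next three lemmas are proved in Sections \ref{app:weight}--\ref{app:calm}.

\begin{lem}\label{lem:weight}
There is $C_1\ge1$ such that $L\preceq C_1V$ and $V\preceq C_1S$.
\end{lem}

\begin{lem}\label{lem:steep}
For every $\eta\in(0,1)$ there is $K$ such that $S\preceq Q_K+\eta V$.
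\end{lem}

\begin{lem}\label{lem:calm}
For every $K$ there are $a$, $a'$ and $C$ such that $Q_K\preceq CN$.
\end{lem}

\begin{proposition}\label{prop:count}
There are positive constants $a,a',u_0,C_2,C$, depending only on $(H,d,\Lambda)$, such that for all $n\ge1$ and $0\le u\le u_0$,
\[
\E\big[\exp\big(u(L-C_2N)\big)\big]\le C .
\]
\end{proposition}

\begin{proof}
Lemma \ref{lem:weight} and Lemma \ref{lem:steep} with $\eta=1/(2C_1)$ give $V\preceq C_1Q_K+\frac12V$. Hence $V\preceq2C_1Q_K$. By Lemmas \ref{lem:weight} and \ref{lem:calm}, we obtain $L\preceq C_2N$, which is the claim.
\end{proof}

The constants $a$ and $a'$ are fixed from now on, and we set $\theta_0=\pi/a'$.

\subsection{The contraction lemma}
Choose $\alpha\in(H,1/d)$ and $\varphi(t)=(t(1-t))_+^\alpha$. By Poisson's integral formula for the Bessel function $J_{\alpha+1/2}$, we have $\widehat\varphi(\omega)=O(|\omega|^{-1-\alpha})$, so Lemma \ref{lem:dec} applies. The condition $\alpha<1/d$ makes $\varphi^{-d}$ integrable on $(0,1)$.

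We realize $B$ as in \eqref{eq:dec} with $\mathcal I=\{0,\dots,n-1\}$, and write $\varphi_k=c_0\varphi(\cdot-k)$. Choose $\eps_j\to0$ such that $L^{\eps_j}([k,k+1])$ converges almost surely for each $k<n$. For continuous $y$, define
\[
\ell_k(y)=\liminf_{j\to\infty}\int_k^{k+1}g_{\eps_j}(y(t))\,dt .
\]
Then $L_k:=L([k,k+1])=\ell_k(Y-h+\xi_k\varphi_k)$ almost surely. In particular, the pairs $(L_k,\I_{G_k})$ are conditionally independent given $Y$.

\begin{lem}\label{lem:contr}
There is $c_1\in(0,\frac12]$ such that, for $\theta_0/2\le|\theta|\le\theta_0$ and $k<n$,
\[
\big|\E[e^{\ii\theta L_k}|Y]\big|\le1-c_1\P(G_k|Y).
\]
\end{lem}

\begin{proof}
Fix $Y$ such that $\P(G_k|Y)>0$, and put $y=Y-h$. There is then $x_0\in\R^d$ with $|y+x_0\varphi_k|\le a'$ on $[k,k+1]$.

{\it Step 1: The local time can be made small.} Let $\rho>0$. Whatever the value of $x_0$, there is a ball $\mathcal B$ of radius one, contained in $\{|x|\le\rho+2\}$, whose distance from $x_0$ is at least $\rho$. For $t\in(k,k+1)$,
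\[
\int_{\mathcal B}g_\eps\big(y(t)+x\varphi_k(t)\big)\,dx\le\varphi_k(t)^{-d}.
\]
If $\rho\varphi_k(t)>a'$, the left-hand side tends to zero with $\eps$, because $|y(t)+x\varphi_k(t)|\ge\rho\varphi_k(t)-a'$ on $\mathcal B$. Fatou's lemma and dominated convergence give
\[
\int_{\mathcal B}\ell_k(y+x\varphi_k)\,dx\le\int_0^1(c_0\varphi)^{-d}\,\I_{\{c_0\varphi\le a'/\rho\}}\,dt .
\]
Fix $\rho$ so large that the right-hand side is at most $a|\mathcal B|/4$. This choice does not depend on $y$. Then $\ell_k(y+x\varphi_k)\le a/2$ on at least half of $\mathcal B$, so that $\P(L_k\le a/2|Y)\ge c$.

{\it Step 2: Two independent copies.} Let $L'_k$ be a conditionally independent copy of $L_k$ given $Y$. On $G_k\cap\{L'_k\le a/2\}$, we have $|\theta|(L_k-L'_k)\in[\theta_0a/4,\pi]$. Hence
\[
1-\big|\E[e^{\ii\theta L_k}|Y]\big|^2=\E\big[1-\cos\theta(L_k-L'_k)\,\big|\,Y\big]\ge c\big(1-\cos(\theta_0a/4)\big)\P(G_k|Y).
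\]
We conclude with the inequality $1-|z|\ge\frac12(1-|z|^2)$.
\end{proof}

\section{Analyticity of the law of the local time}\label{sec:lt}

\begin{theorem}\label{th:lt}
Under Assumption \textbf{(H)}, there are $\delta,C>0$, depending only on $(H,d,\Lambda)$, such that for every $T>0$,
\begin{equation}\label{eq:sector}
\big|\E\big[e^{zL([0,T])}\big]\big|\le C\qquad\text{whenever }\operatorname{Re}z\le\delta|\operatorname{Im}z| .
\end{equation}
The law of $L([0,T])$ is the sum of a possible atom at $0$ and a measure $f(y)\,dy$ on $(0,\infty)$. The density $f$ extends holomorphically to the sector $\{|\operatorname{Im}y|<\delta\operatorname{Re}y\}$, and
\begin{equation}\label{eq:cauchy}
|f^{(k)}(y)|\le C^{k+1}\,k!\,y^{-k-1},\qquad y>0,\ k\ge0 .
\end{equation}
\end{theorem}

\begin{proof}
{\it Step 1: The product bound.} We work on $[0,n]$ as in Section \ref{sec:ingr}. Let $u\ge0$ and $\theta_0/2\le|\theta|\le\theta_0$. By Lemma \ref{lem:contr},
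\[
\big|\E[e^{(u+\ii\theta)L_k}|Y]\big|\le\big|\E[e^{\ii\theta L_k}|Y]\big|+\E[e^{uL_k}-1|Y]\le\E\big[e^{uL_k}-c_1\I_{G_k}\big|Y\big].
\]
For $x\ge1$ we have $x-c_1\le(1-c_1)x^2$, since $c_1\le\frac12$. The last conditional expectation is therefore at most $\E[\exp(2uL_k-c_1\I_{G_k})|Y]$. Taking the product over $k$ and using conditional independence on both sides, we get
\begin{equation}\label{eq:prod}
\big|\E[e^{(u+\ii\theta)L}]\big|\le\E[e^{2uL-c_1N}].
\end{equation}
Put $u_1=\frac12\min(u_0,c_1/C_2)$. By Proposition \ref{prop:count}, the right-hand side of \eqref{eq:prod} is at most $C$ for $u\le u_1$.

{\it Step 2: Scaling.} Set $\delta=u_1/\theta_0$ and $M(z)=\E[e^{zL([0,T])}]$. The function $M$ is entire by Lemma \ref{lem:mom}, and $|M|\le1$ on the left half-plane. It remains to consider $z=u+\ii v$ with $0\le u\le\delta|v|$.

For each $n$, the variable $L([0,T])$ has the law of $(T/n)^{1-Hd}$ times the local time on $[0,n]$ along the curve $h_n(t)=(n/T)^Hh(Tt/n)$. This curve satisfies \textbf{(H)} with the same $\Lambda$. Let $n\ge1$ be the smallest integer such that $\theta:=|v|(T/n)^{1-Hd}\le\theta_0$. Then $u(T/n)^{1-Hd}\le u_1$. If $n=1$, Lemma \ref{lem:mom} gives $|M(z)|\le C$. If $n\ge2$, then $\theta\ge\theta_0/2$ by minimality, and Step 1 gives the same bound. This proves \eqref{eq:sector}.

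{\it Step 3: Inversion.} Let $\psi\in C_c^\infty((0,\infty))$ and $\Psi(z)=\int e^{-zy}\psi(y)\,dy$. The function $\Psi$ is entire, and it decays faster than any power of $|z|$ in the right half-plane. By Fourier inversion,
\[
\E[\psi(L([0,T]))]=\frac1{2\pi\ii}\int_{\ii\R}M(z)\Psi(z)\,dz .
\]
By \eqref{eq:sector}, the imaginary axis may be deformed into the contour $\mathcal L=\{\delta|v|+\ii v:v\in\R\}$. Fubini's theorem then shows that the expectation equals $\int\psi f$, where
\[
f(y)=\frac1{2\pi\ii}\int_{\mathcal L}e^{-zy}M(z)\,dz .
\]
On $\mathcal L$ we have $|e^{-zy}|\le\exp\big(-|v|(\delta\operatorname{Re}y-|\operatorname{Im}y|)\big)$. This gives the holomorphic extension, and differentiation under the integral gives \eqref{eq:cauchy}.
\end{proof}

For $h\equiv x\neq0$ there is an atom at zero, since the path may avoid a neighborhood of $x$. At the starting point one can say more. The identity \eqref{eq:palm} below is of Palm--Khinchin type; the link between fractional local times and Palm theory is due to M\"onch \cite{Monch}.

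\begin{corol}\label{cor:pos}
Let $Hd<1$. The law of $L_1^0$ is absolutely continuous. Its density $f$ is real analytic on $(0,\infty)$ and satisfies
\[
f(y)\ge Hd\;\E\big[\mathrm{Leb}\{x:L_1^x>y\}\big]>0,\qquad y>0 .
\]
\end{corol}

\begin{proof}
We use the jointly continuous version of $(t,x)\mapsto L_t^x$, see \cite{Berman,Pitt}. Let $\psi$ be bounded and continuous, and put $\Phi(y)=\int_0^y\psi$. By the occupation formula,
\[
\int\Phi(L_T^x)\,dx=\int\!\!\int_0^T\psi(L_t^x)\,dL_t^x\,dx=\int_0^T\psi(L_t^{B_t})\,dt .
\]
Since $(B_{t-s}-B_t)_{0\le s\le t}$ is an fBm, $L_t^{B_t}$ has the law of $L_t^0$. Taking expectations and using scaling on the left, we obtain
\[
T^{Hd}\,\E\int\Phi(T^{1-Hd}L_1^x)\,dx=\int_0^T\E[\psi(L_t^0)]\,dt .
\]
We may differentiate at $T=1$, because $\int L_1^x\,dx=1$. With $G(y)=\E[\mathrm{Leb}\{x:L_1^x>y\}]$, this gives
\begin{equation}\label{eq:palm}
\E[\psi(L_1^0)]=Hd\int_0^\infty\psi(y)G(y)\,dy+(1-Hd)\,\E\int\psi(L_1^x)L_1^x\,dx .
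\end{equation}
Both terms on the right are integrals of $\psi$ against positive measures that do not charge $0$. Hence $\P(L_1^0=0)=0$ and $f\ge Hd\,G$ almost everywhere. The inequality holds everywhere, since $f$ is continuous and $G$ is right-continuous.

Finally, with positive probability the path stays during $[0,1]$ in a ball of volume less than $1/y$. On this event the open set $\{x:L_1^x>y\}$ is not empty. Thus $G(y)>0$.
\end{proof}

Since $G$ is nonincreasing, $f$ is bounded away from zero near $0$. The restriction to $(0,\infty)$ in Theorem \ref{th:lt} is therefore necessary for every $H$.

\section{The self-intersection local time}\label{sec:silt}

We now drop Assumption \textbf{(H)} and suppose only that $Hd<3/2$. Let
\[
I_\eps(T)=\int_0^T\!\!\int_0^tg_\eps(B_t-B_s)\,ds\,dt .
\]
As $\eps\to0$, $I_\eps(T)-\E[I_\eps(T)]$ converges in $\mathbb{L}^2$, and its limit is by definition $\gamma_T$. For $d\ge2$ this is \cite[Theorem 1]{HN}. For $d=1$, $I_\eps(T)$ increases to $\frac12\int(L_T^x)^2dx$, which has all moments \cite{HNS}. By scaling, $\gamma_T$ has the law of $T^{2-Hd}\gamma_1$.

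This functional is not additive in time. We shall resample pairs of intervals inside windows that are far apart in space, so that different windows do not interact.

\subsection{Effective windows}
Take a smooth function supported in $[0,1]$, with values in $[0,1]$, and equal to one on $[\frac13,\frac23]$. Let $\phi$ be its multiple by the constant $c_0$ of Lemma \ref{lem:dec}, and put $\tilde\phi=\phi(\cdot-2)$. For $y\in C([0,3],\R^d)$, set
\[
\alpha_\eps(y)=\int_0^1\!\!\int_2^3g_\eps\big(y(t)-y(s)\big)\,dt\,ds .
\]
The variable $\alpha_\eps(B)$ is a signed sum of the analogues of $I_\eps$ on $[0,3]$, $[0,2]$, $[1,3]$ and $[1,2]$, and its mean converges. Hence it converges in $\mathbb{L}^2$. Fix a sequence $\eps_j\to0$ along which it converges almost surely. Let $\alpha(y)=\lim_j\alpha_{\eps_j}(y)$ if this limit exists and is finite, and $\alpha(y)=0$ otherwise. For $u,v\in\R^d$, define
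\[
\Box(y;u,v)=\alpha(y+u\phi+v\tilde\phi)-\alpha(y+u\phi)-\alpha(y+v\tilde\phi)+\alpha(y).
\]
The next two lemmas are proved in Section \ref{app:silt}.

\begin{lem}\label{lem:nondeg}
There are $\theta,K,q>0$ such that $p:=\P(B|_{[0,3]}\in\Gamma)>0$, where
\[
\Gamma=\Big\{y:\ \sup_{[0,3]}|y-y(0)|\le K,\ \ \iint_{|u|,|v|\le K}\big(1-\cos\theta\,\Box(y;u,v)\big)\,du\,dv\ge q\Big\}.
\]
\end{lem}

The set $\Gamma$ is invariant under the addition of constants. We put
\[
\varpi=\max\Big(\frac1{Hd},\frac1{2-2H}\Big).
\]

\begin{lem}\label{lem:windows}
For every $D>0$ there is $C_D\ge3$ with the following property. Let $m\ge1$ and $M\ge C_Dm^\varpi$ be integers. For $1\le k\le m$, let $t_k=2kM$ and
\[
E_k=\big\{(B_{t_k+u})_{u\in[0,3]}\in\Gamma\big\}\cap\big\{|B_{t_k}-B_{t_l}|>D\text{ for all }1\le l<k\big\}.
\]
Then $\P\big(\sum_{k=1}^m\I_{E_k}<pm/4\big)\le Ce^{-cm}$.
\end{lem}

\subsection{Decay of the characteristic function}

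\begin{theorem}\label{th:silt}
Let $Hd<3/2$ and $\beta=\big((2-Hd)(1+\varpi)\big)^{-1}$. There are $c,C>0$ such that
\begin{equation}\label{eq:decay}
\big|\E[e^{\ii\lambda\gamma_1}]\big|\le C\exp(-c|\lambda|^\beta),\qquad\lambda\in\R .
\end{equation}
Consequently, $\gamma_1$ has a density $f\in C^\infty(\R)$ with $\sup|f^{(k)}|\le C^{k+1}(k!)^{1/\beta}$ for all $k\ge0$.
\end{theorem}

For planar Brownian motion, the exponent is $\beta=1/2$.

\begin{proof}
{\it Step 1: The parameters.} Choose $\rho$ such that two independent standard Gaussian vectors both have norm at most $\rho$ with probability at least $1-p/16$. Put $\rho'=\rho+K$ and $D=2(K+\rho+\rho')+1$.

By symmetry it suffices to consider large positive $\lambda$. Define the real number $n$ by $\lambda=\theta n^{2-Hd}$, so that $\lambda\gamma_1$ has the law of $\theta\gamma_n$. Let $m$ be the largest integer for which $M=\lceil C_Dm^\varpi\rceil$ satisfies $2mM+3\le n$. Then $m\ge c\lambda^\beta$.

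By Lemma \ref{lem:dec}, we may write
\[
B=Y+\sum_{k=1}^m\big(\xi_k\,\phi(\cdot-t_k)+\zeta_k\,\tilde\phi(\cdot-t_k)\big),
\]
where $Y$ and the standard Gaussian vectors $\xi_k,\zeta_k$ are all independent. Note that $B_{t_k}=Y_{t_k}$. Let $E'_k=E_k\cap\{|\xi_k|,|\zeta_k|\le\rho\}$. These events are conditionally independent given $Y$. By Lemma \ref{lem:windows} and a binomial tail bound,
\begin{equation}\label{eq:many}
\P\Big(\sum_k\I_{E'_k}<pm/8\Big)\le Ce^{-cm}.
\end{equation}

{\it Step 2: Separation of the windows.} Write $Y^k(u)=Y_{t_k+u}$ for $u\in[0,3]$, and define
\begin{align*}
\mathcal K&=\big\{k:\ \sup|Y^k-Y_{t_k}|\le K+\rho,\ \ |Y_{t_k}-Y_{t_l}|>D\text{ for all }l<k\big\},\\
\mathcal S&=\big\{k:\ |\xi_k|,|\zeta_k|\le\rho'\big\}.
\end{align*}
The set $\mathcal K$ depends only on $Y$, and $E_k'\subset\{k\in\mathcal K\}$. We condition on $Y$, on $\mathcal S$, and on the pairs $(\xi_k,\zeta_k)$ with $k\notin\mathcal K\cap\mathcal S$. The remaining vectors are then independent. Their common law $\mu$ is the standard Gaussian law conditioned on the ball of radius $\rho'$.

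For $k\in\mathcal K\cap\mathcal S$, the path on $[t_k,t_k+3]$ stays within distance $K+\rho+\rho'$ of $Y_{t_k}$. The images of two such windows are therefore at distance at least one. Splitting the double integral that defines $I_\eps(n)$, we find
\[
I_\eps(n)=F^\eps+\sum_{k\in\mathcal K\cap\mathcal S}\Big(F_k^\eps(\xi_k)+\tilde F_k^\eps(\zeta_k)+\alpha_\eps(Y^k+\xi_k\phi+\zeta_k\tilde\phi)\Big)+e_\eps .
\]
Here the constant $F^\eps$ and the functions $F^\eps_k,\tilde F_k^\eps$ are determined by the conditioning. The remainder collects the interactions between different windows, and $|e_\eps|\le Cm^2\sup_{|x|\ge1}g_\eps(x)$, which tends to zero with $\eps$.

{\it Step 3: Symmetrization.} Two applications of the Cauchy--Schwarz inequality, as in \cite{Gotze}, give for any real measurable function $F$,
\[
\Big|\int e^{\ii F}d\mu^{\otimes2}\Big|^4\le\int\cos\big(F(x',z')-F(x',z)-F(x,z')+F(x,z)\big)\,d\mu^{\otimes4}.
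\]
The right-hand side does not change if functions of one variable are added to $F$. We apply this to each window, so that $F^\eps_k$ and $\tilde F^\eps_k$ disappear.

By Fubini's theorem, almost surely $\alpha_{\eps_j}(Y^k+x\phi+z\tilde\phi)$ converges for almost every $(x,z)$. Letting $\eps=\eps_j\to0$, we obtain
\begin{equation}\label{eq:chi}
\big|\E[e^{\ii\theta\gamma_n}]\big|\le\E\Big[\prod_{k\in\mathcal K\cap\mathcal S}\chi_k^{1/4}\Big],
\end{equation}
where
\[
\chi_k=\int\cos\theta\,\Box\big(Y^k+x\phi+z\tilde\phi;\,x'-x,\,z'-z\big)\,d\mu^{\otimes4}\in[0,1].
\]

{\it Step 4: Conclusion.} In the integral that defines $1-\chi_k$, keep only the region where $|x|,|z|\le\rho$ and $|x'-x|,|z'-z|\le K$. The density of $\mu$ is bounded below on its support. By the definition of $\Gamma$, it follows that $1-\chi_k\ge c\,\P(E'_k|Y)$.

Recall that $\P(E'_k|Y)=0$ for $k\notin\mathcal K$. The events $\{k\in\mathcal S\}$ are independent of each other and of $Y$, and have a fixed positive probability. Hence the right-hand side of \eqref{eq:chi} is at most
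\[
\E\Big[\prod_{k=1}^m\big(1-c\,\P(E'_k|Y)\big)\Big]=\E\Big[(1-c)^{\sum_k\I_{E'_k}}\Big].
\]
By \eqref{eq:many}, this is at most $Ce^{-cm}$, which proves \eqref{eq:decay}. The bounds on the density follow by Fourier inversion.
\end{proof}

\section{Some Conclusions}
We have shown that the local time and the renormalized self-intersection local time of fBm have smooth densities in their full ranges of existence. For the local time, the density is analytic on $(0,\infty)$, with bounds that are uniform in the horizon and in the level.

We do not claim that the exponent $\beta$ in Theorem \ref{th:silt} is optimal, since the proof uses only a sparse family of windows. In particular, it leaves open whether the density of Varadhan's functional is analytic. It would also be of interest to determine the largest sector in which \eqref{eq:sector} holds, and to treat several time parameters, where the time ordering used in Lemma \ref{lem:comp} is not available.

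\section{Appendix}\label{sec:app}

\subsection{Proofs of Lemmas \ref{lem:mom} and \ref{lem:dec}}\label{app:prel}

\begin{proof}[Proof of Lemma \ref{lem:mom}]
For $0\le s<t$,
\begin{equation}\label{eq:onestep}
\E[g_\eps(b_t)|\F_s]=g_{\eps+\sigma^2(t-s)^{2H}}\big(\E[b_t|\F_s]\big)\le C(t-s)^{-Hd}.
\end{equation}
For $0<s<t$, the quantity $\E[g_\eps(b_s)g_{\eps'}(b_t)]$ converges to the density of $(b_s,b_t)$ at the origin as $\eps,\eps'\to0$. By \eqref{eq:onestep}, it is bounded by $Cs^{-Hd}(t-s)^{-Hd}$, which is locally integrable. Hence $\E[L^\eps(I)L^{\eps'}(I)]$ converges, and $L^\eps(I)$ is Cauchy in $\mathbb{L}^2$. Integrating \eqref{eq:onestep} and letting $\eps\to0$ gives \eqref{eq:m1}.

Next, write $L^\eps(I)^{k+1}$ as $(k+1)!$ times an integral over $t_0<\dots<t_k$. Apply \eqref{eq:onestep} successively to the last $k$ factors and compute the Dirichlet integral. This gives
\[
\E[L^\eps(I)^{k+1}|\F_s]\le\frac{(k+1)!\,C^k}{\Gamma(1+k(1-Hd))}\,\E[L^\eps(I)|\F_s].
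\]
By Fatou's lemma the same bound holds for $L(I)$. Multiplying by $u^k/k!$ and summing over $k$ yields \eqref{eq:m2}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:dec}]
It suffices to treat $d=1$. For finitely many $a_j\in\R$ and $t_j\ge0$, let $P(\omega)=\sum_ja_j(e^{\ii\omega t_j}-1)$. By the spectral representation of fBm,
\[
\operatorname{Var}\Big(\sum_ja_jB_{t_j}\Big)=c\int_\R|P(\omega)|^2|\omega|^{-1-2H}d\omega .
\]
Since $\varphi(-k)=0$ for $k\ge0$, we have
\[
\sum_ja_j\varphi(t_j-k)=\frac1{2\pi}\int_\R e^{-\ii k\omega}\widehat\varphi(\omega)P(\omega)\,d\omega .
\]
These numbers are Fourier coefficients of the periodic function $\sum_{l\in\mathbb Z}(\widehat\varphi P)(\omega+2\pi l)$. Since $\alpha>H$, the sum $\sum_l|\widehat\varphi(\omega+2\pi l)|^2|\omega+2\pi l|^{1+2H}$ is bounded in $\omega$. The inequalities of Bessel and Cauchy--Schwarz therefore give
\[
\sum_{k\ge0}\Big(\sum_ja_j\varphi(t_j-k)\Big)^2\le C\operatorname{Var}\Big(\sum_ja_jB_{t_j}\Big).
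\]
Thus, if $c_0^2C\le1$, the kernel $\E[B_sB_t]-c_0^2\sum_{k\in\mathcal I}\varphi(s-k)\varphi(t-k)$ is nonnegative definite. Let $Y$ be a centered Gaussian process with this covariance. Its increments have variance at most $|t-s|^{2H}$, so it has a continuous version. The process \eqref{eq:dec} then has the covariance of $B$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:weight}}\label{app:weight}

{\it Step 1: From $L$ to $V$.} Let $1\le k<n$ and $m_t=\E[b_t|\F_{k-1}]$. For $t\in[k,k+1]$, the conditional variance of each component of $b_t$ lies between $\sigma^2$ and $4\sigma^2$. By Lemma \ref{lem:mom} and \eqref{eq:peetre}, the variable $X_k=L([k,k+1])$ satisfies
\[
2\,\E[X_ke^{X_k}|\F_{k-1}]\le C\int_k^{k+1}w(m_t)\,dt\le\E[X_k'|\F_{k-1}],\qquad X_k'=C'\int_k^{k+1}w(b_t)\,dt,
\]
for some $C'\ge1$. Lemma \ref{lem:comp}(i) with $R=1$ and $s=C'$ gives $L([1,n])\preceq C'V$. Moreover $L([0,1])\preceq0$ by Lemma \ref{lem:mom}. Hence $L\preceq C'V$.

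{\it Step 2: A Gaussian estimate at each scale.} Put $\rho_R=R^H$. We claim that for every $\eta\in(0,1)$ there is $C_\eta$ such that, for all $R$ and $t\ge R$,
\begin{equation}\label{eq:doubling}
\P(|b_t|\le\rho_R|\F_{t-R})\le\E\Big[C_\eta\rho_R^d\,\I_{\{|b_t|\le1\}}+\eta\,w(b_t/\rho_R)^2\,\Big|\,\F_{t-R}\Big].
\end{equation}
Given $\F_{t-R}$, the vector $b_t/\rho_R$ is Gaussian with covariance $\sigma^2\mathrm{Id}$ and some mean $m$. If $|m|\geq 2$, the left-hand side of \eqref{eq:doubling} is at most $Ce^{-c|m|^2}$. By \eqref{eq:peetre}, the second term on the right contributes at least $c\eta\,w(m)^2$. This proves \eqref{eq:doubling} when $|m|$ exceeds a constant $K_\eta$. When $|m|\le K_\eta$, we have $\P(|b_t|\le1|\F_{t-R})\ge c_\eta\rho_R^{-d}$, and the first term suffices.

{\it Step 3: From $V$ to $S$.} We apply Lemma \ref{lem:comp}(ii) to
\[
x_t=\rho_R^{-A}\,\I_{\{|b_t|\le\rho_R,\ t\ge R\}},\qquad
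x'_t=2e\,\rho_R^{-A}\Big(C_\eta\rho_R^d\,\I_{\{|b_t|\le1\}}+\eta\,w(b_t/\rho_R)^2\Big).
\]
Since $R\rho_R^{d-A}=R^{-1}$, we may take $M=s=C'_\eta R^{-1}$. These numbers are summable over dyadic $R$, so \eqref{eq:sum} allows us to add the resulting estimates.

Splitting the scales according to whether $\rho_R\le|y|$ or not, one checks that
\[
w(y)\le C\sum_R\rho_R^{-A}\,\I_{\{|y|\le\rho_R\}},\qquad\sum_R\rho_R^{-A}\,w(y/\rho_R)^2\le Cw(y).
\]
The omitted times $t<R$ contribute at most $C\sum_RR\rho_R^{-A}<\infty$ to $V$. Altogether, $V\preceq C''_\eta S+C\eta V$, where $C$ does not depend on $\eta$. Choosing $\eta$ with $C\eta\le\frac12$ completes the proof.\qed

\subsection{Proof of Lemma \ref{lem:steep}}\label{app:steep}
Put $\nu=(1-H)/2$, so that $H+\nu=1-\nu$.

{\it Step 1: Deviation from a straight line.} For $t\ge0$ and dyadic $r$, define
\[
\Delta_r(t)=\frac{b_t-b_{t-r}}r,\qquad\Theta_r(t)=\sup_{|u|\le2r}\big|\E[b_{t+u}|\F_t]-b_t-u\Delta_r(t)\big| .
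\]
For $u\le0$ the conditional expectation is simply $b_{t+u}$. The curve $h$ contributes at most $4\Lambda r^H$ to the expression inside the norm. By \eqref{eq:mvn}, $B$ contributes $c_H\int_{-\infty}^tk_{r,u}(t-v)\,dW_v$, where
\[
k_{r,u}(v)=(v+u)_+^\kappa-v^\kappa-\frac ur\big(v^\kappa-(v-r)_+^\kappa\big),\qquad v>0 .
\]
We split this integral according to the lag $t-v$. The lag ranges over $(0,4r]$ for $R=4r$, and over $(R/2,R]$ for $R\ge8r$. Let $\Theta_{r,R}(t)$ be the supremum over $|u|\le2r$ of the norm of the corresponding piece. It is a function of the increments of $W$ on $[t-R,t]$, and
\begin{equation}\label{eq:theta}
\Theta_r(t)\le4\Lambda r^H+\sum_{R\ge4r}\Theta_{r,R}(t),\qquad\E[\Theta_{r,R}(t)]\le Cr^H(r/R)^{2-H}.
\end{equation}

Let us check the bound on the mean. For $R=4r$, the piece is an orthogonal projection of a combination of increments of $B$. The bound then follows from scaling and Kolmogorov's criterion. For $R\ge8r$, note that $k_{r,0}=0$. By the mean value theorem, $|\partial_uk_{r,u}(v)|\le Crv^{\kappa-2}$ for $v\ge4r$. The $L^2$ norm of $\partial_uk_{r,u}$ on $(R/2,R]$ is thus at most $CrR^{H-2}$. Integrating over $|u|\le 2r$ gives the bound.

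For a large constant $K_0$, to be chosen in Step 3, introduce the events
\[
A_{r,R}(t)=\big\{\Theta_{r,R}(t)>K_0\,r^{1-\nu}(r/R)^{1-H}\big\},\qquad R\ge4r .
\]
By \eqref{eq:borell} and \eqref{eq:theta},
\begin{equation}\label{eq:cost}
\P(A_{r,R}(t))\le2\exp(-cK_0^2\,q_{r,R}),\qquad q_{r,R}:=r^{2\nu}(R/r)^2\ge R^{2\nu}.
\end{equation}
If, for a given $r$, none of the events $A_{r,R}(t)$ occurs, then $\Theta_r(t)\le K_1r^{1-\nu}$, where $K_1=4\Lambda+CK_0$.

{\it Step 2: Visits that are not calm.} Call a visit $t$ \emph{$r$-isolated} if $t-j$ is not a visit for any integer $1\le j<r$. Put
\[
x_t^{r,R}=\I_{\{t\text{ is an }r\text{-isolated visit}\}}\,\I_{A_{r,R}(t)} .
\]
Let $t$ be a visit that is not the first one in $t+\mathbb Z$. Suppose that $x^{r,R}_t=0$ for all $r$ and $R$. We show that $t$ is calm.

Let $j\ge1$ be the smallest integer such that $t-j$ is a visit, and let $r_*$ be the largest dyadic integer not exceeding $j$. Then $t$ is $r$-isolated for all $r\le r_*$, so that $\Theta_r(t)\le K_1r^{1-\nu}$ for these $r$. Taking $u=-j$ in $\Theta_{r_*}(t)$ gives
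\[
|\Delta_{r_*}(t)|\le\frac{|b_t-b_{t-j}|+\Theta_{r_*}(t)}j\le2+K_1 .
\]
Taking $u=-2r$ in $\Theta_r(t)$ gives $|\Delta_{2r}(t)-\Delta_r(t)|\le K_1r^{-\nu}$. Summing over $r<r_*$, we obtain $|\Delta_1(t)|\le2+CK_1$. Therefore
\[
\sup_{0\le u\le2}|\E[b_{t+u}|\F_t]|\le1+2|\Delta_1(t)|+\Theta_1(t)\le5+CK_1=:K ,
\]
and $t$ is $K$-calm. The visits that are first in their class modulo $\mathbb Z$ have Lebesgue measure at most one. We have thus proved that
\begin{equation}\label{eq:Sdec}
S\le1+Q_K+\sum_r\sum_{R\ge4r}\int_0^nx_t^{r,R}\,dt .
\end{equation}

{\it Step 3: The exceptional visits.} Two distinct $r$-isolated visits in the same class modulo $\mathbb Z$ are at distance at least $r$. Hence the integral of $x^{r,R}$ over a block $J_k$ of length $R$ is at most $M=R/r$. We take $s=R^{-\nu}$. Then
\[
M/s=(R/r)^{1+\nu}r^\nu\le q_{r,R}.
\]

Write $b_t=m+Z$ with $m=\E[b_t|\F_{t-R}]$. The pair $(Z,\I_{A_{r,R}(t)})$ is independent of $\F_{t-R}$, and the components of $Z$ have variance at most $R^{2H}$. By \eqref{eq:peetre},
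\[
\E[w(b_t)|\F_{t-R}]\ge cR^{-HA}w(m).
\]
Since $w(b_t)\ge2^{-A}$ at a visit, \eqref{eq:peetre} and the Cauchy--Schwarz inequality also give
\[
\E[x_t^{r,R}|\F_{t-R}]\le2^Aw(m)\,\E\big[(1+|Z|)^A\I_{A_{r,R}(t)}\big]\le CR^{HA}w(m)\,\P(A_{r,R}(t))^{1/2}.
\]
Combining these two bounds with \eqref{eq:cost}, we obtain
\[
2e^{M/s}\,\E[x_t^{r,R}|\F_{t-R}]\le CR^{2HA}\exp\big((1-cK_0^2)q_{r,R}\big)\,\E[w(b_t)|\F_{t-R}].
\]
Since $q_{r,R}\ge R^{2\nu}$, we can fix $K_0$ so large that the factor in front of the last expectation is at most $\eta R^{-2}$ for all $r$ and $R$.

Now let $x'_t=\eta R^{-2}w(b_t)$. Its integral over a block is at most $R^{-1}\le s$. Lemma \ref{lem:comp}(ii) yields
\[
\int_0^nx_t^{r,R}\,dt-\eta R^{-2}V\in\mathcal C(4R^{-\nu}).
\]
Over the dyadic pairs with $R\ge4r$, we have $\sum R^{-\nu}<\infty$ and $\sum R^{-2}\le1$. The lemma follows from \eqref{eq:sum} and \eqref{eq:Sdec}.\qed

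\subsection{Proof of Lemma \ref{lem:calm}}\label{app:calm}
Let $t<n-1$ and $k=\lfloor t\rfloor+1$, so that $[k,k+1]\subset[t,t+2]$. We work on the $\F_t$-measurable event that $t$ is $K$-calm.

Restricting the integral in \eqref{eq:m1} to $[k+\frac12,k+1]$ shows that $\E[L([k,k+1])|\F_t]\ge2a$ for some $a>0$ depending on $K$. The conditional second moment is bounded by Lemma \ref{lem:mom}. By the Paley--Zygmund inequality, there is $p_0>0$ such that
\[
\P\big(L([k,k+1])\ge a\,\big|\,\F_t\big)\ge3p_0 .
\]
For $a'$ large, \eqref{eq:m1} gives $\P(L([k,k+1])>a'|\F_t)\le p_0$. Moreover,
\[
\sup_{[t,t+2]}|b|\le K+\sup_{0\le u\le2}\Big|c_H\int_t^{t+u}(t+u-v)^\kappa\,dW_v\Big| .
\]
The last supremum is independent of $\F_t$, and its law does not depend on $t$. For $a'$ large, the left-hand side therefore exceeds $a'$ with conditional probability at most $p_0$. Hence $\P(G_k|\F_t)\ge p_0$ whenever $t$ is $K$-calm.

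We apply Lemma \ref{lem:comp}(ii) with $R=M=1$, $s=2e/p_0$ and
\[
x_t=\I_{\{t\text{ is }K\text{-calm},\ t<n-1\}},\qquad x'_t=s\,\I_{G_{\lfloor t\rfloor+1}}\I_{\{t<n-1\}} .
\]
The remaining times contribute at most one to $Q_K$. This gives $Q_K\preceq sN$.\qed

\subsection{Proofs of Lemmas \ref{lem:nondeg} and \ref{lem:windows}}\label{app:silt}

\begin{proof}[Proof of Lemma \ref{lem:nondeg}]
By Lemma \ref{lem:dec}, adding $u\phi+v\tilde\phi$ to $B$ amounts to shifting two standard Gaussian vectors. The law of the shifted path thus has a density with respect to the law of $B$, bounded in $\mathbb{L}^2$ locally uniformly in $(u,v)$. Hence $\alpha_{\eps_j}(B+u\phi+v\tilde\phi)$ converges to $\alpha(B+u\phi+v\tilde\phi)$ in $\mathbb{L}^1$, locally uniformly in $(u,v)$.

Let $e_1$ be the first coordinate vector. The law of $B$ has full support among continuous paths starting at $0$. Hence the event
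\[
\Omega_0=\Big\{\sup_{[0,1]}|B|<1,\ \ \sup_{[2,3]}|B-20e_1|<1\Big\}
\]
has positive probability. Let $\mathcal U=\{u:|c_0u-10e_1|\le5\}$ and $\mathcal V=\{v:|c_0v+10e_1|\le1\}$.

On $\Omega_0$, for $u\in\mathcal U$ and $v\in\mathcal V$, the first coordinate of $B+u\phi$ is at most $16$ on $[0,1]$, while that of $B$ is at least $19$ on $[2,3]$. Likewise, the first coordinate of $B+v\tilde\phi$ is at least $8$ on $[2,3]$, while that of $B$ is at most $1$ on $[0,1]$. Thus
\[
\alpha(B+u\phi)=\alpha(B+v\tilde\phi)=\alpha(B)=0,\qquad\Box(B;u,v)=\alpha(B+u\phi+v\tilde\phi).
\]

Now let $s\in[\frac13,\frac23]$ and $t\in[\frac73,\frac83]$. On $\Omega_0$, the point $B_t+c_0v-B_s$ lies within distance $3$ of $10e_1$. For small $\eps$, it follows that
\[
\int_{\mathcal U}g_\eps(B_t+c_0v-B_s-c_0u)\,du\ge\tfrac12c_0^{-d}.
\]
Integrating in $s,t,v$ and using the $\mathbb{L}^1$ convergence, we get
\[
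\E\Big[\I_{\Omega_0}\iint_{\mathcal U\times\mathcal V}\Box(B;u,v)\,du\,dv\Big]>0 .
\]
So $\Box(B;u,v)\neq0$ on a set of positive $\P\otimes du\otimes dv$ measure. For at least one $\theta\in\{1,\sqrt2\}$, the same is then true of $1-\cos\theta\,\Box(B;u,v)$. It remains to take $K$ large and $q$ small.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:windows}]
{\it Step 1: The remote past.} For $u\in[-1,3]$, write $B_{t_k+u}-B_{t_k}=U_k(u)+f_k(u)$, where
\[
f_k(u)=c_H\int_{-\infty}^{t_k-M}\big((t_k+u-v)^\kappa-(t_k-v)^\kappa\big)\,dW_v .
\]
The process $f_k$ is $\F_{t_k-M}$-measurable, and $U_k$ is independent of $\F_{t_k-M}$. We have $f_k(0)=0$, and the first three derivatives of $f_k$ have standard deviation at most $CM^{H-1}$. Writing $\|\cdot\|$ for the norm of $C^2([-1,3])$, we deduce that $\E\|f_k\|\le CM^{H-1}$.

{\it Step 2: Smooth shifts.} We use the description of the Cameron--Martin space by fractional integrals, as in \cite[Section 3.2]{CLRS}. Let $f\in C^2([-1,3])$ be deterministic, with $f(0)=0$. Let $\chi$ be a fixed smooth function that vanishes near $-1$ and equals one on $[0,3]$. If $\mathcal J^a$ denotes the Riemann--Liouville integral of order $a$ based at $-1$, then
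\[
\chi f=\mathcal J^{H+1/2}\big(\mathcal J^{3/2-H}(\chi f)''\big).
\]
Thus, on $[0,3]$, the process $U_k+f$ is obtained from $U_k$ by adding to $W$ a drift on $[t_k-1,t_k+3]$ whose $L^2$ norm is at most $C\|f\|$. By the Cameron--Martin formula and Pinsker's inequality,
\[
|\P(U_k+f\in\Gamma)-\P(U_k\in\Gamma)|\le C\|f\| .
\]
By stationarity of the increments, $\P(U_k+f_k\in\Gamma)=p$. It follows that
\[
\P\big(U_k+f_k\in\Gamma\,\big|\,\F_{t_k-M}\big)\ge p-CM^{H-1}-C\|f_k\| .
\]
For a fixed small $\eta>0$ and $C_D$ large, this is at least $3p/4$ on $\{\|f_k\|\le\eta\}$.

{\it Step 3: Counting.} The points $B_{t_l}$ with $l<k$ are $\F_{t_k-M}$-measurable. The conditional density of $B_{t_k}$ given this $\sigma$-field is at most $CM^{-Hd}$. The conditional probability that $B_{t_k}$ is within distance $D$ of one of these points is therefore at most $CmD^dM^{-Hd}$. For $C_D$ large this is at most $p/4$, since $\varpi Hd\ge1$.

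Consequently, the event $\tilde E_k=E_k\cup\{\|f_k\|>\eta\}$ has conditional probability at least $p/2$ given $\F_{t_k-M}$. It belongs to $\F_{t_{k+1}-M}$, because $M\ge3$. Hence $\sum_k\I_{\tilde E_k}$ stochastically dominates a binomial variable with parameters $m$ and $p/2$, and
\[
\P\Big(\sum_k\I_{\tilde E_k}<pm/4\Big)\le e^{-cm}.
\]
Finally, by \eqref{eq:borell} and since $\varpi(2-2H)\ge1$,
\[
\P\Big(\max_k\|f_k\|>\eta\Big)\le2m\exp(-cM^{2-2H})\le Ce^{-cm}.
\]
Outside this last event, $\I_{\tilde E_k}=\I_{E_k}$ for all $k$. This completes the proof.
\end{proof}

\end{document}
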